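\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\ka}{{\mathcal A}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kw}{{\mathcal W}}
\newcommand{\gm}{{\mathfrak M}}
\newcommand{\gggg}{{\mathfrak g}}
\newcommand{\OO}{{\rm O}}
\newcommand{\D}{{\rm D}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
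\newcommand{\End}{{\rm End}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\str}{{\rm str}}
\newcommand{\db}{\bar\partial}

\begin{document}
\title[Generalized Calabi--Yau structures and derived Torelli]
{Generalized Calabi--Yau structures, gerbes, and a derived Global Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This article is about the action of the discrete group $\OO(H^*(M,\IZ))$ on the periods of generalized Calabi--Yau structures on the differentiable manifold $M$ underlying a K3 surface. The action comes from string theory, where it contains mirror symmetry \cite{AM}. We want to know which geometric operations it records.

Up to scaling, a generalized Calabi--Yau structure $\varphi$ on $M$ is either $\exp(B+i\omega)$, with $\omega$ symplectic, or $\exp(B)\sigma$, with $\sigma$ a holomorphic two-form \cite{Hitchin}. Huybrechts \cite{Huy} showed that their periods fill a $22$-dimensional domain $\widetilde Q\subset\IP(H^*(M,\IC))$. The structures of the second kind, which we call \emph{of complex type}, fill a hyperplane section. Such a structure is a K3 surface $X$ together with a gerbe $\alpha\in H^2(X,\ko^*)$, and so it has a derived category $\D(\varphi)$ of $\alpha$-twisted coherent sheaves. In general $X$ is not algebraic and $\alpha$ has infinite order.

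For the smaller group $\OO(H^2(M,\IZ))$ the answer is due to Borcea and Donaldson \cite{Borcea,Don}: diffeomorphisms realize exactly the isometries that preserve the orientation of the positive directions. In \cite[Sect.~4]{Huy} it is pointed out that nothing comparable is available for $\OO(H^*(M,\IZ))$, and derived equivalences are proposed as the substitute. This has been confirmed for $X$ projective and $\alpha$ torsion. The existence of equivalences is due to Mukai, Orlov, and Huybrechts--Stellari \cite{Mukai,Orlov,HS2}, and the restriction on the orientation to Huybrechts--Macr\`i--Stellari \cite{HMS2} and Reinecke \cite{Reinecke}. These periods, however, form only a countable union of $19$-dimensional subsets of the $21$-dimensional hyperplane section. Outside of them there are results for untwisted surfaces with trivial Picard group \cite{HMS1}, a duality for certain elliptic fibrations due to Donagi and Pantev \cite{DP}, and constructions of stable bundles on non-projective surfaces \cite{Buskin,PT}.

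We will prove the statement for all periods of complex type. Let $\OO^+(H^*(M,\IZ))$ be the group of isometries of the Mukai lattice that preserve the orientation of the four positive directions.

\begin{theorem}\label{main}
Let $\varphi$ and $\varphi'$ be arbitrary generalized Calabi--Yau structures of complex type on $M$. An automorphism $g$ of $H^*(M,\IZ)$ is induced by a Fourier--Mukai equivalence $\D(\varphi)\cong\D(\varphi')$ if and only if
$$g\in\OO^+(H^*(M,\IZ))\quad{\rm and}\quad g[\varphi]\in\IC\cdot[\varphi'].$$
In particular, $\D(\varphi)$ and $\D(\varphi')$ are Fourier--Mukai equivalent if and only if the two periods lie in the same $\OO^+(H^*(M,\IZ))$-orbit.
\end{theorem}

As a consequence, one can attach a category to every point of a dense invariant subset of $\widetilde Q$, and this category is a complete invariant of the orbit. The subset contains the structures $\exp(i\omega)$ for which $\omega$ admits a Lagrangian torus fibration. Thus, all the mirrors of such a structure are derived equivalent, whether they are algebraic or not.

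Gerbes of infinite order also simplify the classical theory. A very general gerbe on a very general K3 surface carries no coherent sheaves except those with finite support. We show that a Fourier--Mukai kernel preserving the class of a point deforms to this situation. This gives a short proof of the orientation theorem of \cite{HMS2,Reinecke}, which is not used here.

Some questions are not answered. We do not describe the equivalences that act trivially on cohomology, and we attach no category to a period that is not orthogonal to any integral isotropic class. Nor do we decide whether every symplectic form on $M$ is K\"ahler, which is the other main problem raised in \cite{Huy}.

\medskip

The paper is organized as follows. In Section \ref{Cat} we introduce $\D(\varphi)$ and the action of Fourier--Mukai transforms on cohomology. Sections \ref{Inst} and \ref{Ell} show that every primitive isotropic class orthogonal to $\varphi$ is the class of a point on some Fourier--Mukai partner. For classes of positive rank the partner is a moduli space of instantons, and for classes of rank zero it is obtained by regluing an elliptic fibration. Deformations of kernels are studied in Section \ref{Def}. The last section contains the proof of the theorem and its consequences.

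%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The derived category of a generalized Calabi--Yau structure}\label{Cat}

We write $\pt=(0,0,1)\in H^*(M,\IZ)$ for the class of a point and
$$\langle(r,c,s),(r',c',s')\rangle=c\cdot c'-rs'-sr'$$
for the Mukai pairing. The Picard group of a generalized Calabi--Yau structure is $\Pic(\varphi):=[\varphi]^\perp\cap H^*(M,\IZ)$. Standard facts on K3 surfaces can be found in \cite{K3}.

If $\sigma$ is the holomorphic two-form of a complex structure on $M$ and $\omega$ is a K\"ahler class, then the real and imaginary parts of $\sigma$ and $\exp(i\omega)$ orient the four positive directions of $H^*(M,\IR)$. This orientation is independent of the complex structure and invariant under diffeomorphisms \cite{Don}. So it does not matter how another K3 surface is identified with $M$. Isometries preserving it will be called \emph{oriented}. Examples are $-{\rm id}$, multiplication by $\exp(\ell)$ with $\ell\in H^2(M,\IR)$, and reflections in $(-2)$-classes.

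Since coherent sheaves on non-algebraic manifolds need not have global locally free resolutions, we use Block's description of the derived category.

\begin{definition}
Let $\theta$ be a $\db$-closed $(0,2)$-form on a compact complex manifold $Z$. A \emph{$\theta$-complex} is a bounded $\IZ$-graded differentiable vector bundle $E$ with an operator $\IE$ of total degree one on $\ka^{0,*}(Z,E)$ that satisfies the Leibniz rule for $\db$ and
$$\IE^2=-2\pi i\,\theta\cdot{\rm id}.$$
The homotopy category of $\theta$-complexes is denoted $\D(Z,\theta)$.
\end{definition}

Locally one can write $\theta=\db a$, and $\IE+2\pi i a$ then defines a perfect complex of $\ko$-modules. By \cite[Sect.~4.2]{Block}, see also \cite{Ant}, this identifies $\D(Z,\theta)$ with the bounded derived category of twisted $\ko$-modules with coherent cohomology, for the gerbe obtained from $[\theta]$ by the exponential map $H^2(Z,\ko)\to H^2(Z,\ko^*)$. A $\theta$-complex has a class $[E]=\sum(-1)^j[E^j]$ in topological K-theory and hence a Mukai vector $v(E)=\ch(E)\sqrt{{\rm td}(Z)}$. Changing $\theta$ by a $\db$-exact form changes neither the category nor these classes.

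\begin{definition}
Let $\varphi=\sigma+\varphi_4$ be of complex type, let $X$ be the K3 surface defined by $\sigma$, and let $\theta$ be the unique $(0,2)$-form with $\sigma\wedge\theta=\varphi_4$. Then $\D(\varphi):=\D(X,\theta)$.
\end{definition}

If $\varphi=\exp(B)\sigma$, then $\theta=B^{0,2}$. As $H^3(M,\IZ)=0$, every gerbe on every K3 surface occurs. For generalized complex tori, categories of this kind are studied in \cite{Tori}.

\begin{lemma}\label{hodge}
Let $Z$ be K\"ahler and let $B\in H^2(Z,\IR)$ satisfy $B^{0,2}=[\theta]$. For every $\theta$-complex $E$ one has $\exp(-B)\ch(E)\in\bigoplus H^{p,p}(Z)$. In particular, $v(E)\in\Pic(\varphi)$ for $E\in\D(\varphi)$.
\end{lemma}

\begin{proof}
We may assume that $\theta=\beta^{0,2}$ for a closed form $\beta$ representing $B$. Choose a connection $\nabla$ on the graded bundle $E$ and consider the superconnection ${\mathbb A}=\IE+\nabla^{1,0}$. Up to the usual powers of $2\pi i$, the form $\str\exp(-{\mathbb A}^2-2\pi i\beta)$ represents $\exp(-B)\ch(E)$.

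Give a $(p,q)$-form with values in endomorphisms of degree $e$ the weight $q+e-p$. The component of ${\mathbb A}^2+2\pi i\beta$ of weight two is $\IE^2+2\pi i\theta=0$, and the remaining ones have weight $\le0$. Only $e=0$ contributes to the supertrace, so our class lies in $\bigoplus_{p\ge q}H^{p,q}$. Since it is real, the assertion follows.
\end{proof}

\begin{example}\label{generic}
If $\Pic(\varphi)=\IZ\cdot\pt$, then $X$ contains no curves and, by the lemma, there are no twisted sheaves of positive rank. So all objects of $\D(\varphi)$ have finite support. This is the case for a very general period of complex type. The abstract category does not depend on such a $\varphi$ (cf.\ \cite{Verb}), which explains why Theorem \ref{main} is about Fourier--Mukai equivalences.
\end{example}

Let $\varphi$ and $\varphi'$ correspond to $(X,\theta)$ and $(X',\theta')$. A \emph{kernel} is an object $P\in\D(X\times X',\theta'-\theta)$. It defines
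$$\Phi_P:\D(\varphi)\to\D(\varphi'),\quad E\mapsto Rp'_*(p^*E\otimes P),$$
and $\Phi_P^H(x):=p'_*(p^*x\cdot v(P))$ on cohomology. We write $P_x$ for $\Phi_P(\ko_x)$, the restriction of $P$ to $\{x\}\times X'$. We say that $P$ is \emph{invertible}, or that $\Phi_P$ is a \emph{Fourier--Mukai equivalence}, if $P$ has an inverse for the convolution of kernels.

Direct images are only ever taken of complexes whose twist is pulled back from the target. Grauert's coherence theorem and relative duality \cite{RRV} are local on the target, and so they apply. As usual, it follows that $Q:=P^\vee[2]$ is left and right adjoint to $P$ on the level of kernels (cf.\ \cite{CW}). The next proposition is well known for projective surfaces, see \cite{FM}.

\begin{proposition}\label{crit}
{\rm i)} The map $\Phi_P^H$ is integral, is compatible with convolution, and sends $[\varphi]$ into $\IC\cdot[\varphi']$. Moreover, $\Phi^H_P(v(E))=v(\Phi_P(E))$.

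{\rm ii)} The kernel $P$ is invertible if and only if $\Ext^*(\ko_x,\ko_y)\to\Ext^*(P_x,P_y)$ is bijective for all $x,y\in X$. In this case $\Phi_P^H$ is an isometry.
\end{proposition}

\begin{proof}
i) Let $q:Y\times X\to Y$ be a projection and let $E$ be twisted by a form on $Y$. Then $Rq_*E$ is computed by the fibrewise Dolbeault complex of $E$. This is a family of elliptic complexes with the symbol of $\db\otimes[E]$. It is homotopy equivalent to a bounded complex of vector bundles on $Y$, which represents its index and which underlies the twisted complex $Rq_*E$ by \cite[Sect.~3]{Block}. The index theorem for families gives $[Rq_*E]=q_![E]$.

Hence $\Phi^H_P$ is induced by the corresponding operation in topological K-theory. This proves all claims except the one on the periods. For the latter, Lemma \ref{hodge} shows that $\exp(-B')\circ\Phi_P^H\circ\exp(B)$ is given by a sum of $(p,p)$-classes. It therefore maps $\sigma$ to a multiple of $\sigma'$.

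ii) The condition is clearly necessary. If it holds, then the cone of the unit $\ko_\Delta\to Q\circ P$ has trivial derived fibre at every point of $X\times X$. So $Q\circ P\cong\ko_\Delta$, and by adjunction $\End(P\circ Q)=\IC$. The composition of the counit and the unit
$$P\circ Q\to\ko_{\Delta'}\to P\circ Q$$
becomes an isomorphism after convolution with $P$, so it is a non-zero scalar. Thus $P\circ Q$ is a non-trivial direct summand of $\ko_{\Delta'}$, and hence equal to it.

The map $\Phi^H_{\ko_\Delta}$ is idempotent by i) and unipotent because $\ch(\ko_\Delta)$ begins with $[\Delta]$. So it is the identity, and $\Phi^H_Q$ is inverse to $\Phi^H_P$. Since $v(Q)=v(P)^\vee$, it is also its adjoint for the Mukai pairing.
\end{proof}

\begin{example}\label{basic}
The following are oriented Fourier--Mukai equivalences.

i) The shift, which acts by $-{\rm id}$, and the direct image under an isomorphism of K3 surfaces.

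ii) The tensor product with a differentiable line bundle $L$ endowed with any $\db$-operator. It acts by $\exp(c_1(L))$ and changes $[\theta]$ by $c_1(L)^{0,2}$.

iii) The twist in a spherical object $S$, i.e.\ one with $\Ext^*(S,S)\cong H^*(S^2,\IC)$. Its kernel is the cone of $S^\vee\boxtimes S\to\ko_\Delta$, and it acts as the reflection in $v(S)$. The proof that it is an equivalence only uses Serre duality (\cite{ST}, \cite[Sect.~8.1]{FM}).

A gerbe is trivial on any smooth rational curve $C\subset X$. So iii) applies to a line bundle on $C$, whose Mukai vector is of the form $(0,[C],k)$. The resulting equivalence fixes $\pt$ and induces the reflection in $[C]$ on $\pt^\perp/\IZ\cdot\pt=H^2(M,\IZ)$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Instantons and isotropic classes of positive rank}\label{Inst}

Let $v=(r,c,s)$ be primitive and isotropic with $r>0$. Then $v=r\exp(b)$, where $b=c/r$. The condition $v\in\Pic(\varphi)$ says that $[\theta]=b^{0,2}$. So the gerbe is torsion, but $X$ can be any K3 surface. We will construct a partner by deforming Mukai's moduli spaces \cite{Mukai} together with the hyperk\"ahler metric. Closely related arguments appear in \cite{BBH,Buskin,PT}.

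One case has to be treated separately. Call $v$ \emph{exceptional} if there is an integral class
$$u=r_0\exp(b)+r_0^{-1}\pt,\qquad r_0>0.$$
Write $u=(r_0,c_0,s_0)$. Since $\langle u,u\rangle=c_0^2-2r_0s_0=-2$ and $H^2(M,\IZ)$ is even, $r_0$ and $c_0$ are coprime. The class $r_0u-\pt=r_0^2\exp(b)$ is primitive and hence equal to $v$. Therefore, the reflection in $u$ maps $\pt$ to $-v$. Note that $v$ is exceptional if $r=1$. In what follows we set $w:=u$ if $v$ is exceptional and $w:=v$ otherwise. There is a differentiable Hermitian bundle $E_w$ with Mukai vector $w$.

Let $h$ be a hyperk\"ahler metric on $M$ and let $W_h\subset H^2(M,\IR)$ be its three-space of self-dual classes. An \emph{instanton} is a unitary connection whose trace-free curvature $F_0$ is anti-self-dual. The bundle $\End(E)$ of an instanton is holomorphic for each of the complex structures of $h$, and its holomorphic sections are parallel. If the instanton is irreducible with Mukai vector $x$, then Serre duality and Riemann--Roch give
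\begin{equation}\label{dim}
h^0(\End(E))=h^2(\End(E))=1,\qquad h^1(\End(E))=\langle x,x\rangle+2.
\end{equation}
In particular, $\langle x,x\rangle\ge-2$.

For $N\ge2$, let $\kw_N$ be the set of positive three-spaces in $H^2(M,\IR)$ that are not orthogonal to any integral class $\xi\ne0$ with $\xi^2\ge-N$. It is the complement of a locally finite union of submanifolds of codimension three in a connected manifold, so it is connected. By Yau's theorem, the surjectivity of the period map, and the Global Torelli theorem, every point of $\kw_N$ is of the form $W_h$. The metric $h$ is unique up to scaling and diffeomorphisms acting trivially on cohomology, and locally on $\kw_N$ it can be chosen to vary smoothly.

\begin{lemma}\label{nobubble}
There is an $N$, depending only on $w$, with the following property. If $W_h\in\kw_N$ and an instanton has Mukai vector $w+n\cdot\pt$ with $n\ge0$, then it is irreducible and $n=0$.
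\end{lemma}

\begin{proof}
The energy $\|F_0\|^2$ is determined by the Mukai vector and decreases with $n$, so it is bounded in terms of $w$. Decompose the instanton into irreducible summands with Mukai vectors $w_j=(r_j,c_j,s_j)$. The trace of $F_0$ on the $j$-th summand is a closed anti-self-dual form representing $-2\pi i(c_j-r_jb)$. Hence the integral class $r(c_j-r_jb)$ is orthogonal to $W_h$ and its square is bounded from below in terms of $w$. For $N$ large it must vanish. Thus
$$w_j=r_j\exp(b)+n_j\pt,\qquad\langle w_j,w_j\rangle=-2r_jn_j\ge-2,$$
with $n_j\in\IQ$.

Suppose $w=v$. Since $v$ is not exceptional, $\langle w_j,w_j\rangle\ne-2$. So $n_j\le0$ for all $j$, whereas $\sum n_j=n\ge0$. Hence $n=0$ and all $w_j$ are positive multiples of the primitive class $v$. There is thus only one summand.

Suppose $w=u$. Each $r_j$ is divisible by $r_0$, so again there is only one summand. Its Mukai vector has square $-2-2r_0n$, which forces $n=0$.
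\end{proof}

Fix such an $N$. Let $\gm_h(w)$ be the moduli space of instantons on $E_w$ inducing a fixed connection with harmonic curvature on $\det(E_w)$, modulo gauge transformations of determinant one. If $w=v$ and $H^3(\gm_h(v),\IZ)=0$, then there is a differentiable universal bundle $\ke$ on $\gm_h(v)\times M$. It is unique up to line bundles on the first factor.

\begin{lemma}\label{moduli}
Let $W_h\in\kw_N$. Then $\gm_h(w)$ is not empty. If $w=v$, then it is diffeomorphic to $M$, and the class $v(\ke)$ defines an oriented isometry $H^*(\gm_h(v),\IZ)\cong H^*(M,\IZ)$.
\end{lemma}

\begin{proof}
We first show that the validity of the assertion does not depend on $W_h\in\kw_N$. Consider a smooth family of metrics over a small ball in $\kw_N$. All instantons are irreducible by Lemma \ref{nobubble}. They are unobstructed, since the bundle of self-dual two-forms is trivial and flat. So the moduli spaces form a manifold that maps submersively to the ball.

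By Uhlenbeck's compactness theorem \cite[Sect.~4.4]{DK}, a sequence of instantons for a convergent sequence of metrics has a subsequence that converges, away from finitely many points, to an instanton with Mukai vector $w+n\cdot\pt$, $n\ge0$. By Lemma \ref{nobubble} one has $n=0$, so the convergence holds everywhere. The family is therefore proper, and hence differentiably trivial. If one fibre is diffeomorphic to $M$, then the universal bundle exists over the whole family and its class is constant. As $\kw_N$ is connected, it remains to treat a single metric.

Choose a primitive sublattice $L\subset H^2(M,\IZ)$ of signature $(1,1)$ containing $c$. Choose $H\in L$ with $H^2>0$ that is not orthogonal to any $0\ne\xi\in L$ with $\xi^2\ge-N$, and a very general period $\sigma\in L^\perp\otimes\IC$. Then ${\rm Re}(\sigma)$, ${\rm Im}(\sigma)$, and $H$ span a point of $\kw_N$. After possibly changing the sign of $H$, it belongs to a projective K3 surface with ample class $H$ on which $w$ is algebraic.

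On this surface there exist $H$-semistable sheaves with Mukai vector $w$ \cite[Ch.~10]{K3}. For any of them, the sum of the reflexive hulls of its slope-stable factors has Mukai vector $w+n\cdot\pt$ with $n\ge0$. By Donaldson's theorem this sum carries a Hermite--Einstein connection, which is an instanton. Lemma \ref{nobubble} now shows that the sheaf is slope-stable and locally free. Thus $\gm_h(w)$ is the moduli space of semistable sheaves, and it is not empty. For $w=v$ it is a K3 surface by \cite{Mukai}, and its twisted universal bundle induces an oriented isometry by \cite[Sect.~5]{HS1}.
\end{proof}

\begin{proposition}\label{posrank}
Let $\varphi$ be of complex type and let $v\in\Pic(\varphi)$ be primitive and isotropic of positive rank. Then there is an oriented Fourier--Mukai equivalence $\D(\varphi')\cong\D(\varphi)$ that maps $\pt$ to $v$.
\end{proposition}

\begin{proof}
Choose a K\"ahler class on $X$ that is not orthogonal to any non-zero element of $\NS(X)$, and let $h$ be the corresponding hyperk\"ahler metric. Then $W_h\in\kw_N$. We may assume that $\theta$ is the harmonic representative of $b^{0,2}$. The $\db$-operator of any point of $\gm_h(w)$ then makes $E_w$ a $\theta$-complex.

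If $v$ is exceptional, this object is spherical by \eqref{dim}. The associated twist, followed by the shift, maps $\pt$ to $v$.

Otherwise, let $Y:=\gm_h(v)$. The local form of the Kobayashi--Hitchin correspondence (\cite[Ch.~VII]{Kob}, \cite[Sect.~6.4]{DK}) identifies $Y$ with an open subset of the moduli space of simple $\db$-operators on $E_v$ with square $-2\pi i\theta$. Its proof takes place in the deformation complex of $\End(E_v)$, which does not see the scalar $\theta$. So $Y$ is a complex surface, and it is covered by open sets carrying holomorphic universal families with bijective Kodaira--Spencer maps. By Lemma \ref{moduli} it is a K3 surface. The local families glue up to a gerbe on $Y$, which is given by some $(0,2)$-form $\theta'$. This makes $\ke$ a kernel in $\D(Y\times X,\theta-\theta')$.

We verify the condition of Proposition \ref{crit}. For $y\ne y'$, a holomorphic section of $\ke_y^\vee\otimes\ke_{y'}$ is parallel and hence zero. By Serre duality and $\langle v,v\rangle=0$, all $\Ext^j(\ke_y,\ke_{y'})$ vanish. For $y=y'$, the map is bijective in degree zero and is the Kodaira--Spencer map in degree one. It is also bijective in degree two, since by Serre duality the one-dimensional space $\Ext^2(\ke_y,\ke_y)$ is spanned by products of classes of degree one. Hence $\ke$ is invertible. It maps $\pt$ to $v$ and is oriented by Lemma \ref{moduli}.
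\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Elliptic fibrations and isotropic classes of rank zero}\label{Ell}

An isotropic class of rank zero imposes no condition on the gerbe, but it makes the surface elliptic. As in \cite{DP}, we will twist a relative Fourier--Mukai transform by translations and line bundles. The observation that removes all assumptions on the singular fibres is that both twists can be concentrated near a single smooth fibre.

Let $\pi:X\to\IP^1$ be an elliptic K3 surface, not necessarily with a section, and let $f$ be the class of a fibre. Choose a coordinate $z$ such that the fibres over $|z|\le2$ are smooth, and put
$$U_0=\{|z|<2\},\qquad U_\infty=\{|z|>1\}\cup\{\infty\},\qquad A=U_0\cap U_\infty.$$
We write $X_U$ for $\pi^{-1}(U)$. Fix a function $\chi(|z|)$ that is zero for $|z|\le4/3$ and one for $|z|\ge5/3$.

A holomorphic vector field on $X_A$ tangent to the fibres generates fibrewise translations. These preserve $\sigma$ and are isotopic to the identity. Regluing $X_{U_0}$ and $X_{U_\infty}$ by such a translation produces another elliptic K3 surface.

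\begin{lemma}\label{reglue}
{\rm i)} Every elliptic K3 surface is obtained in this way from a projective one that has a line bundle of degree one on the fibres.

{\rm ii)} Every class in $H^2(X,\ko)$ is represented by $\theta=\db(\chi\eta)$, where $\eta$ is a $\db$-closed $(0,1)$-form on $X_A$. Twisted sheaves for this $\theta$ are pairs of ordinary sheaves on $X_{U_0}$ and $X_{U_\infty}$, glued over $A$ up to a topologically trivial line bundle $L$. Every topologically trivial line bundle on $X_A$ occurs.
\end{lemma}

\begin{proof}
i) Define $\xi$ by $\iota_\xi\sigma=\pi^*(dz/z)$ and reglue by its flow at time $t\in\IC$. The flow at time $t\chi$ identifies the new surface differentiably with $X$, preserving the fibres. It pulls $\sigma$ back to $\sigma+t\,\pi^*(d\chi\wedge dz/z)$, so the new period is $[\sigma]\pm2\pi it f$.

As $f$ is primitive, there is an integral class $a$ with $a\cdot f=1$. For suitable $t$ it is orthogonal to the new period. Then $a$ is the class of a line bundle and, since $(a+kf)^2>0$ for $k\gg0$, the new surface is projective. Regluing it at time $-t$ gives back $X$.

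ii) The open sets $U_0$ and $U_\infty$ are Stein, so the Leray spectral sequence gives $H^2(X_{U_0},\ko)=H^2(X_{U_\infty},\ko)=0$. Hence the Mayer--Vietoris map $H^1(X_A,\ko)\to H^2(X,\ko)$ is surjective. The form $\theta$ has the primitives $\chi\eta$ on $X_{U_0}$ and $(\chi-1)\eta$ on $X_{U_\infty}$. Their difference is $\eta$, so $L$ is the trivial bundle with $\db$-operator $\db\pm2\pi i\eta$.
\end{proof}

\begin{proposition}\label{rankzero}
Let $\varphi$ be of complex type and let $v\in\Pic(\varphi)$ be primitive and isotropic of rank zero. Then there is an oriented Fourier--Mukai equivalence $\D(\varphi')\cong\D(\varphi)$ that maps $\pt$ to $v$.
\end{proposition}

\begin{proof}
Write $v=(0,c,d)$. The case $c=0$ is trivial, so assume that $c$ is a non-zero isotropic class in $\NS(X)$. If $X$ is projective, a sequence of reflections in smooth rational curves maps $\pm c$ to a positive multiple of the fibre class of an elliptic fibration. If $X$ is not projective, then $\pm c$ is already of this form \cite[Ch.~2, 8, 17]{K3}. By Example \ref{basic} we may therefore assume that
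$$v=(0,mf,d),\qquad m>0,\quad\gcd(m,d)=1.$$

By Lemma \ref{reglue}, $X$ is obtained from a projective surface $S\to\IP^1$ by regluing with a translation $\tau=\exp(\xi)$, and the gerbe is given by a line bundle $L$ on $S_A$ associated with a form $\eta$. Thus, a twisted sheaf on $X$ consists of sheaves $E_0$ on $S_{U_0}$ and $E_\infty$ on $S_{U_\infty}$ with an isomorphism $E_0\cong L\otimes\tau^*E_\infty$ over $A$.

Since $S$ has a line bundle of fibre degree one, Bridgeland's theorem \cite[Thm.~5.3]{Br} provides an elliptic K3 surface $T\to\IP^1$ and a sheaf $P$ on $T\times_{\IP^1}S$ that is an invertible kernel. Over a smooth fibre, $P$ is a universal family of the stable bundles of rank $m$ and degree $d$.

\smallskip

\emph{The twists on $T$.} For $\lambda\in\IC$ let $\tau_\lambda=\exp(\lambda\xi)$ and let $L_\lambda$ be the line bundle associated with $\lambda\eta$. If $y\in T_A$, then $L_\lambda\otimes\tau_\lambda^*P_y$ is again stable of rank $m$ and degree $d$. By Atiyah's classification it is determined by its determinant. So there is a unique fibrewise automorphism $\tau'_\lambda$ of $T_A$ with
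$$L_\lambda\otimes\tau_\lambda^*P_{\tau'_\lambda(y)}\cong P_y\qquad{\rm for~all~}y.$$
It depends holomorphically on $\lambda$ and is the identity for $\lambda=0$. Hence it is a translation, and it is the exponential of a vector field along the fibres.

Two families of simple bundles that are isomorphic on all fibres differ by a line bundle on the parameter space. Applied over $T_A\times\IC$, this gives line bundles $L'_\lambda$ on $T_A$ with
\begin{equation}\label{glue}
P\cong(L_\lambda'^{-1}\boxtimes L_\lambda)\otimes(\tau'_\lambda\times\tau_\lambda)^*P\qquad{\rm on~}T_A\times_AS_A.
\end{equation}
As $L'_0$ is trivial, all $L'_\lambda$ are topologically trivial.

\smallskip

\emph{The kernel.} Let $X'$ be the K3 surface obtained from $T$ by regluing with $\tau'_1$, and let $\theta'$ be the form on $X'$ associated with $L_1'$. The isomorphism \eqref{glue} for $\lambda=1$ glues the restrictions of $P$ over $U_0$ and $U_\infty$ to a kernel
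$$P'\in\D(X'\times X,\theta-\theta')$$
supported on $X'\times_{\IP^1}X$. The condition of Proposition \ref{crit} is local over $\IP^1$, and locally $P'$ is $P$. Hence $P'$ is invertible.

\smallskip

\emph{The action on cohomology.} Near the fibres over $z=0$ the forms $\theta$ and $\theta'$ vanish, and $P'$ restricts to an equivalence between two elliptic curves. Such an equivalence acts on rank and degree by a matrix in ${\rm SL}(2,\IZ)$. Thus $g:=\Phi^H_{P'}$ maps $\pt$ to $v$, and it maps the isotropic plane with basis $(f',\pt)$ to the one with basis $(f,\pt)$ with determinant one. Here $f'$ is the fibre class of $X'$.

It remains to see that $g$ is oriented. The orientation of the positive directions is given by the real and imaginary parts of $\exp(B)\sigma$ and $\exp(B+i\omega)$. The map $g$ preserves the oriented plane defined by the first of these classes. Its orthogonal complement has signature $(2,20)$ and contains $f$ and $\pt$. Pairing with $(f,\pt)$ identifies any positive plane in this complement with $\IR^2$, and so orients it. As
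$$\langle\pt,\exp(B+i\omega)\rangle=-1,\qquad{\rm Im}\langle f,\exp(B+i\omega)\rangle=f\cdot\omega>0,$$
this orientation and the one given by $\exp(B+i\omega)$ differ by a sign that is the same for $X$ and $X'$. Since $g$ has determinant one on the isotropic planes, it is oriented.
\end{proof}

\begin{remark}
For $m=1$ and $d=0$ the construction interchanges the twist of the fibration and the gerbe. This is the duality of \cite{DP}, where it is proved when the singular fibres are nodal and one of the two twists is torsion. For K3 surfaces neither assumption is needed.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deformations of the kernel}\label{Def}

In this section $P\in\D(X\times X',\theta'-\theta)$ is an invertible kernel such that $g:=\Phi_P^H$ fixes $\pt$. We will show that $g$ is oriented. The strategy of deforming $P$ to a situation with few objects is that of \cite{HMS2}, where the deformation is formal, and of \cite{Reinecke}, where it is algebraic and uses torsion gerbes. Here we deform over a full neighbourhood in the space of structures of complex type.

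Let $\mu_t$, with $t$ in a neighbourhood of $0\in\IC^{20}$, be the Beltrami differentials of the Kuranishi family of $X$. They depend holomorphically on $t$. Restricting forms to the new antiholomorphic tangent bundle identifies the Dolbeault algebra of $X_t$ with $\ka^{0,*}(X)$, endowed with the differential $\db+[\iota_{\mu_t},\partial]$. Under this identification we put $\theta_{t,s}:=\theta+s\bar\sigma$ for small $s\in\IC$. The period of $(X_t,\theta_{t,s})$ is
$$[\sigma_t]+\Big(\int\sigma_t\wedge\theta_{t,s}\Big)\pt.$$
By the Local Torelli theorem, the periods identify the space of $(t,s)$ with an open subset of $\widetilde Q\cap\pt^\perp$.

Do the same for $X'$. We obtain a neighbourhood of $0\in\IC^{42}$ whose points $\zeta$ parametrize pairs $(X_\zeta,\theta_\zeta)$, $(X'_\zeta,\theta'_\zeta)$. Let $\Gamma$ be the set of those $\zeta$ for which $g$ maps the first period to the second. Since $g$ preserves $\pt^\perp$, this is a smooth germ of dimension $21$, and it projects isomorphically to either factor.

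\begin{lemma}\label{ext}
The space $\Ext^2(P,P)$ has dimension $22$. For any $x\in X$ the linear form
$$\ell:\Ext^2(P,P)\to\IC,\qquad\gamma\mapsto\int_{\{x\}\times X'}\str(\gamma)\wedge\sigma'$$
is non-zero.
\end{lemma}

\begin{proof}
Convolution with $P$ identifies $\Ext^2(\ko_\Delta,\ko_\Delta)$ with $\Ext^2(P,P)$, compatibly with the restriction to $x$. The local-to-global spectral sequence for $\ko_\Delta$ has the terms $H^p(X,\bigwedge^qT_X)$, whatever the twist. These vanish for $p+q$ odd, so the spectral sequence degenerates. In degree two its terms are $H^2(\ko)$, $H^1(T_X)$, and $H^0(\bigwedge^2T_X)$, of total dimension $22$.

The last of them maps onto $\bigwedge^2T_xX=\Ext^2(\ko_x,\ko_x)$. Hence $\Ext^2(P,P)\to\Ext^2(P_x,P_x)$ is surjective. Finally, the trace $\Ext^2(P_x,P_x)\to H^2(X',\ko)$ is non-zero, as it is Serre dual to $\IC\to\End(P_x)$.
\end{proof}

\begin{proposition}\label{deform}
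Represent $P$ by a twisted complex $(E,\IE)$. For $\zeta\in\Gamma$ near $0$ there are operators on $E$, depending continuously on $\zeta$ and equal to $\IE$ for $\zeta=0$, that define kernels $P_\zeta\in\D(X_\zeta\times X'_\zeta,\theta'_\zeta-\theta_\zeta)$.
\end{proposition}

\begin{proof}
The idea is that $P$ has $22$ obstructions to deforming over the $42$-dimensional parameter space, one of which is redundant.

Let $\gggg^*=\ka^{0,*}(X\times X',\End(E))$, with the total grading and the differential $D=[\IE,\,\cdot\,]$. This is an elliptic complex with cohomology $\Ext^*(P,P)$. Choose metrics, and let $G$ be the Green operator and $\|\cdot\|_k$ the Sobolev norm for some large $k$.

Choose a connection $\nabla$ on $E$ and let $\mu_\zeta$ be the Beltrami differential of $X_\zeta\times X'_\zeta$. The operator $\IE_\zeta:=\IE+[\iota_{\mu_\zeta},\nabla^{1,0}]$ satisfies the Leibniz rule for the deformed complex structure. For $a\in\gggg^1$ put
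$$R(\zeta,a):=(\IE_\zeta+a)^2+2\pi i(\theta'_\zeta-\theta_\zeta)\in\gggg^2.$$
This is holomorphic in $(\zeta,a)$, as a map from the Sobolev space of order $k+1$ to that of order $k$. It vanishes at $(0,0)$, where its derivative in $a$ is $D$. By the implicit function theorem there is a holomorphic germ $a(\zeta)\in{\rm Im}(D^*)$ with $a(0)=0$ such that $R(\zeta):=R(\zeta,a(\zeta))$ satisfies $D^*R(\zeta)=0$. Let
$$\kappa(\zeta)\in\Ext^2(P,P)$$
be the harmonic part of $R(\zeta)$. Then $R=\kappa+GD^*DR$.

The Bianchi identity $[\IE_\zeta+a,R]=0$ gives $\|DR\|_{k-1}\le C|\zeta|\,\|R\|_k$. Hence, for small $\zeta$,
\begin{equation}\label{bianchi}
\|R(\zeta)-\kappa(\zeta)\|_k\le C|\zeta|\,|\kappa(\zeta)|.
\end{equation}
So $\kappa(\zeta)=0$ implies $R(\zeta)=0$. Together with $D^*a=0$ this is an overdetermined elliptic system, so $a(\zeta)$ is then smooth, and $\IE_\zeta+a(\zeta)$ defines a kernel $P_\zeta$. Its Mukai vector is that of $P$. By Proposition \ref{crit}, i), we conclude that
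\begin{equation}\label{incl}
\kappa^{-1}(0)\subset\Gamma.
\end{equation}

Now let $\zeta$ be arbitrary and restrict $\IE_\zeta+a(\zeta)$ to $\{x\}\times X'_\zeta$. Write the restriction as $\db_E+e$, where $\db_E$ preserves the grading of $E$ and $e$ is a sum of forms with values in endomorphisms of non-zero degree. Then $\str[\db_E,e]=\db\,\str(e)=0$ and, since $e$ is odd, $\str(e^2)=0$. Thus the supertrace of the square is $\str(\db_E^2)$, which represents $-2\pi i\,c_1(P_x)^{0,2}$. Since $v(P_x)=g(\pt)=\pt$, the rank and the first Chern class of $P_x$ vanish. Therefore
$$\int_{\{x\}\times X'}\str(R(\zeta))\wedge\sigma'_\zeta=0.$$
Using $\sigma'_\zeta=\sigma'+O(|\zeta|)$ and \eqref{bianchi}, we find
$$|\ell(\kappa(\zeta))|\le C|\zeta|\,|\kappa(\zeta)|.$$

By Lemma \ref{ext} we can complete $\ell$ to a basis $\ell,\ell_1,\dots,\ell_{21}$ of the dual of $\Ext^2(P,P)$. For small $\zeta$ the last inequality shows that $\kappa(\zeta)=0$ as soon as all $\ell_j(\kappa(\zeta))$ vanish. So $\kappa^{-1}(0)$ is defined by $21$ holomorphic equations in $\IC^{42}$ and has dimension at least $21$ at the origin. In view of \eqref{incl}, it coincides with $\Gamma$ near $0$.
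\end{proof}

\begin{corollary}\label{orient}
If a Fourier--Mukai equivalence fixes $\pt$, then it is oriented.
\end{corollary}

\begin{proof}
For all $x\in X$ one has $\End(P_x)=\IC$ and $\Ext^{j}(P_x,P_x)=0$ for $j<0$. By semicontinuity for elliptic complexes and the compactness of $X$, the same holds for all $(P_\zeta)_x$ if $\zeta\in\Gamma$ is small. Choose such a $\zeta$ for which $(X'_\zeta,\theta'_\zeta)$ is as in Example \ref{generic}. Then $(P_\zeta)_x$ has finite support, and so it is a shift of the structure sheaf of a point (the argument of \cite[Lem.~4.5]{FM} is local).

It follows, as in \cite[Cor.~5.23]{FM}, that $P_\zeta$ is a shift of a sheaf which is flat over $X_\zeta$ with fibres of length one. This sheaf is a twisted line bundle on the graph of a holomorphic map $F:X_\zeta\to X'_\zeta$. The shift is even, because $g(\pt)=\pt$. Hence the leading term of $v(P)=v(P_\zeta)$ is the class of the graph, and the isometry $\bar g$ of $\pt^\perp/\IZ\cdot\pt=H^2(M,\IZ)$ induced by $g$ is $F_*$.

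Its adjoint $F^*$ is then an isometry as well. So $F$ has degree one and is an isomorphism of K3 surfaces, and $\bar g$ is oriented. Finally, an isometry fixing $\pt$ is of the form $\exp(\lambda)\circ\bar g$ with $\lambda\in H^2(M,\IZ)$, where $\bar g$ is extended by the identity on $H^0\oplus H^4$. Thus $g$ is oriented.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global Torelli and the mirrors of a symplectic structure}\label{GT}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g$ be an isometry with $g[\varphi]\in\IC\cdot[\varphi']$. By Proposition \ref{crit}, every map induced by a Fourier--Mukai equivalence is of this kind. The class $v:=g(\pt)$ is primitive and isotropic, and it lies in $\Pic(\varphi')$. By Propositions \ref{posrank} and \ref{rankzero}, combined with the shift if the rank is negative, there is an oriented Fourier--Mukai equivalence
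$$\Psi:\D(\varphi'')\cong\D(\varphi')\qquad{\rm with}\quad\Psi^H(\pt)=v.$$
Replacing $g$ by $(\Psi^H)^{-1}\circ g$ changes neither whether it is oriented nor whether it is induced by an equivalence. So we may assume that $g(\pt)=\pt$.

If $g$ is induced by a Fourier--Mukai equivalence, then it is oriented by Corollary \ref{orient}.

Conversely, suppose that $g$ is oriented. Then $\bar g:H^2(X,\IZ)\cong H^2(X',\IZ)$ is a Hodge isometry that preserves the positive cones. After composing with reflections in smooth rational curves on $X'$, it maps a K\"ahler class to a K\"ahler class. By the classical Global Torelli theorem it is then induced by an isomorphism $X\cong X'$. All these maps are realized by the equivalences of Example \ref{basic}, which fix $\pt$. This reduces us to the case $X=X'$ and $g=\exp(\lambda)$ with $\lambda\in H^2(M,\IZ)$. The condition on the periods now reads $[\theta']=[\theta]+\lambda^{0,2}$, and $g$ is induced by the tensor product with a differentiable line bundle of class $\lambda$.
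\end{proof}

For $\varphi=\varphi'$ we obtain the counterpart of the result of Borcea and Donaldson.

\begin{corollary}
For every $\varphi$ of complex type, the group of Fourier--Mukai autoequivalences of $\D(\varphi)$ acts on cohomology with image the stabilizer of $\IC\cdot[\varphi]$ in $\OO^+(H^*(M,\IZ))$.\qed
\end{corollary}

Orlov's criterion in terms of transcendental lattices extends as well. The hypothesis below is satisfied by all K3 surfaces of algebraic dimension zero or two.

\begin{corollary}
Let $X$ and $X'$ be K3 surfaces with non-degenerate N\'eron--Severi lattices. Then ${\rm D}^{\rm b}(X)$ and ${\rm D}^{\rm b}(X')$ are Fourier--Mukai equivalent if and only if there is a Hodge isometry $T(X)\cong T(X')$.
\end{corollary}

\begin{proof}
The condition is necessary by the theorem. Conversely, the orthogonal complement of $T(X)$ in the Mukai lattice contains the hyperbolic plane $H^0\oplus H^4$. By \cite[Thm.~1.14.4]{Nik}, a Hodge isometry of the transcendental lattices therefore extends to $H^*(M,\IZ)$. If the extension is not oriented, compose it with the isometry that is $-{\rm id}$ on $H^0\oplus H^4$ and the identity on $H^2$.
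\end{proof}

Let us finally turn to structures that need not be of complex type. Let $\widetilde Q_{\rm iso}\subset\widetilde Q$ be the set of periods orthogonal to some non-zero integral isotropic class. It is invariant under $\OO(H^*(M,\IZ))$. It is dense, because every period is orthogonal to a real isotropic line and the rational isotropic lines are dense among the real ones.

Suppose $[\varphi]\in\widetilde Q_{\rm iso}$ and let $e\in\Pic(\varphi)$ be primitive and isotropic. The group $\OO^+(H^*(M,\IZ))$ acts transitively on primitive isotropic classes \cite[Ch.~14]{K3}, so we can choose $g$ in this group with $g(e)=\pt$. By the surjectivity of the classical period map, $g[\varphi]$ is the period of a structure $\varphi_e$ of complex type. We call $\varphi_e$ a \emph{mirror} of $\varphi$ with respect to $e$. The theorem immediately gives the following.

\begin{corollary}\label{mirror}
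Up to Fourier--Mukai equivalence, the category $\D(\varphi_e)$ does not depend on $e$ or on any of the other choices. Two structures with periods in $\widetilde Q_{\rm iso}$ have Fourier--Mukai equivalent mirrors if and only if their periods lie in the same $\OO^+(H^*(M,\IZ))$-orbit.\qed
\end{corollary}

\begin{example}
Let $\varphi=\exp(B+i\omega)$ and let $f$ be the fibre class of a Lagrangian torus fibration for $\omega$ with $f\cdot B\in\IZ$. Then $e=(0,f,f\cdot B)$ is an isotropic class in $\Pic(\varphi)$, and $\varphi_e$ is the mirror attached to the fibration. For irrational $B+i\omega$ it is in general a non-algebraic surface with a gerbe of infinite order. Homological mirror symmetry predicts that different fibrations give derived equivalent mirrors. Corollary \ref{mirror} confirms this without any rationality assumption on $\omega$ or $B$.
\end{example}

\end{document}
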